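\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=(\arabic*),itemsep=.3em,leftmargin=2em}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bI}{\mathbb{I}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cR}{\mathcal{R}}
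\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sC}{\mathscr{C}}\newcommand{\sS}{\mathscr{S}}
\newcommand{\sU}{\mathscr{U}}\newcommand{\sW}{\mathscr{W}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fg}{\mathfrak{g}}\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fB}{\mathfrak{B}}\newcommand{\fX}{\mathfrak{X}}\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\rA}{\mathrm{A}}\newcommand{\rD}{\mathrm{D}}\newcommand{\rF}{\mathrm{F}}
\newcommand{\Iw}{\mathrm{Iw}}\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\wh}{wh}

\title{$p$-adic $L$-functions for $\GSp(4)\times\GL(2)$ in all critical regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

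\begin{document}

\begin{abstract}
For cuspidal Hida families on $\GSp(4)$ and $\GL(2)$ of arbitrary tame level, we construct a primitive four-variable $p$-adic $L$-function in each of the three regions of critical values. In the region where the $\GL(2)$ weight dominates, the period is the square of Hida's period of the elliptic modular form. The functions are cross ratios of modular symbols attached to Eisenstein classes on $\GL(n+1)\times\GL(n)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we attach to a pair of Hida families on $\GSp(4)$ and $\GL(2)$ a primitive four-variable $p$-adic $L$-function for each of the three regions in which the degree $8$ $L$-function has critical values. This extends the main theorem of Z.~Liu \cite{Liu24}, which gives an imprimitive function for one of the regions.

Throughout, $p$ is an odd prime, $\bar\bQ_p$ is identified with $\bC$, and $\cO$ is the ring of integers of a finite extension of $\bQ_p$, enlarged when convenient. A \emph{Hida family} is the normalization of a geometrically irreducible component of the spectrum of a cuspidal ordinary Hecke algebra, of any tame level. Let $\sC_1,\sC_2$ be Hida families on $\GL(2),\GSp(4)$, with coordinate rings $\bI_1,\bI_2$ and function fields $F_1,F_2$. For an open subgroup $U^p\subset\hat\bZ^{p,\times}$, put
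\[
 \cG=\bQ^\times_{>0}\backslash\bA_f^\times/U^p,\qquad
 \cM=(\bI_1\widehat\otimes\bI_2)[[\cG]]\otimes_{\bI_1\otimes\bI_2}(F_1\otimes F_2).
\]
A point $(\kappa,x)=(\kappa,x_1,x_2)$ is \emph{classical} if $\kappa=(k,\chi)$ is the $p$-adic avatar of $\chi|\cdot|^k$ with $\chi$ of finite order, $x_1$ comes from an ordinary cusp form of weight $l\geq2$, and $x_2$ comes from an ordinary holomorphic non-CAP cusp form of weight $l_1\geq l_2\geq3$. Any nebentypus is allowed. Let $\pi_x,\Pi_x$ be the corresponding unitary automorphic representations. The point $s=k+\frac{l+l_1+l_2}{2}$ is critical for $L(s,\Pi_x\times\pi_x\times\chi)$ exactly in the following regions, named as in \cite{LR}:
\[
\begin{array}{lc}
 (\rA)& -l\leq k\leq 1-l_1-l_2,\\[.3ex]
 (\rD)& 2-l_2-\min\{l_1,l\}\leq k\leq-\max\{l_1,l\}-1,\\[.3ex]
 (\rF)& -l_1\leq k\leq 1-l-l_2.
\end{array}
\]
At such a point, set
\[
 D(\kappa,x)=E_\infty\cdot E_p\cdot L^{\{p,\infty\}}\Big(k+\frac{l+l_1+l_2}{2},\Pi_x\times\pi_x\times\chi\Big).
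\]

\begin{thm}\label{thm:main}
Let $\sC_1,\sC_2,U^p$ be arbitrary. For each $\star\in\{\rA,\rD,\rF\}$ there is a set $\sS_\star$ of classical points of $\sC_2$, containing
\begin{enumerate}
\item[--] every classical point with $l_2\geq4$ (and $l_1\geq l_2+2$ if $\star=\rF$),
\item[--] every classical point outside a proper Zariski closed subset (with $l_1>l_2$ if $\star=\rF$),
\end{enumerate}
such that the following holds.
\begin{enumerate}
\item There is a unique $\cL^\rA\in\cM$ such that
\[
 \cL^\rA(\kappa,x)=\frac{D(\kappa,x)}{\Omega(x_1)^2}
\]
for all classical $(\kappa,x)$ in the region $(\rA)$ with $x_2\in\sS_\rA$.
\item Let $\star\in\{\rD,\rF\}$ and $x_2^\circ\in\sS_\star$. There are a Zariski open neighborhood $\sU$ of $x^\circ_2$ in $\sC_2$, periods $\Omega_\star(x_2)\in\bC^\times$ for $x_2\in\sU\cap\sS_\star$, and $\cL^\star\in\cM$, such that
\[
 \cL^\rD(\kappa,x)=\frac{D(\kappa,x)}{\Omega(x_1)\,\Omega_\rD(x_2)},\qquad\text{resp.}\qquad
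 \cL^\rF(\kappa,x)=\frac{D(\kappa,x)}{\Omega_\rF(x_2)},
\]
for all classical $(\kappa,x)$ in the region $(\star)$ with $x_2\in\sU\cap\sS_\star$.
\end{enumerate}
In each formula, $\cL^\star$ has no pole along $x$. Here
\begin{enumerate}
\item[--] $L^{\{p,\infty\}}$ contains the Euler factors at all primes other than $p$,
\item[--] $E_\infty,E_p$ are the modified Euler factors of Coates and Perrin-Riou, see \eqref{eq:E},
\item[--] $\Omega(x_1)$ is Hida's period, namely $(-2i)^{l+1}$ times the Petersson norm of the newform at $x_1$ modified at $p$, see Theorem~\ref{thm:Hida}.
\end{enumerate}
\end{thm}

We compare this with earlier work. The existence of three four-variable functions is conjectured in the introduction of \cite{LR}. To our knowledge, none had been constructed for the region (A); algebraicity results there are due to Furusawa--Morimoto \cite{FM} and Chen \cite{Chen}. For the region (D), there are functions of one variable \cite{Liu23}, three variables \cite{LR} and four variables \cite{Liu24}. The last one omits the Euler factors at a finite set of primes, is evaluated at points \'etale over weight space, and carries a Bessel period and Fourier coefficients that depend on auxiliary data and may vanish. Theorem~\ref{thm:main} restores all the Euler factors, needs no \'etaleness, and has a nonzero period. For the region (F), after \cite{LPSZ,LZ}, Graham and Rockwood \cite{GR} constructed a four-variable function on small Coleman families. They allow positive slope, which we do not, but their formula contains uncomputed zeta integrals at the ramified primes.

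The theorem falls short of the full conjectural picture in three ways. First, a non-dense set of points with $l_2=3$ (or $l_1=l_2+1$ in the region (F)) may be missing from $\sS_\star$. Membership is the nonvanishing condition of \S\ref{sec:setup}, which for these weights concerns central values, and we have not proved that it always holds. In particular, the explicit formula of \cite{Liu24}, which allows $l_2=3$, is not superseded. Second, the periods $\Omega_\rD,\Omega_\rF$ are not explicit (but see Remark~\ref{rmk:Liu}). Third, we do not bound the denominators by congruence ideals.

The main difficulty in the region (A) is that the period is quadratic in the Petersson norm, whereas the integrals of Furusawa and Novodvorsky involve the elliptic modular form only once. We transfer $\Pi$ to $\GL(4)$, and pair it with Eisenstein classes attached to $\pi\boxplus\pi'\boxplus\chi$ on $\GL(5)$ and to $\pi'\boxplus\chi$ on $\GL(3)$. The quotient of the two pairings is $L(\Pi\times\pi)$ times unknown constants. These constants cancel if we divide by the same quotient for a sum $\sigma_1\boxplus\sigma_2$ of two modular forms in place of $\Pi$, and for that sum Hida's Rankin--Selberg $p$-adic $L$-functions are available. The technical point is a $p$-adic modular symbol for two classes neither of which is cuspidal (\S\ref{sec:symbols}).

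Several of these ideas have precedents. Eisenstein classes were inserted in Rankin--Selberg modular symbols by Mahnkopf \cite{Mah}, and cross ratios of $L$-values were used for algebraicity by Chen \cite{Chen}. The $p$-adic interpolation of cuspidal modular symbols goes back to \cite{KMS,Jan}, and we use the open orbit viewpoint of \cite{LLSS,LS}. Removing boundary terms by twisting is classical for $\GL(2)$ \cite{Ste}. The comparison with $\sigma_1\boxplus\sigma_2$ is modeled on the use of Yoshida lifts in \cite{Liu24}.

\section{Notation and review of Hida theory and Eisenstein cohomology}

\subsection{Notation}
Let $\psi$ be the character of $\bQ\backslash\bA$ with $\psi_\infty(x)=e^{2\pi ix}$, and $\Gamma_\bC(s)=2(2\pi)^{-s}\Gamma(s)$. Write $G_n=\GL(n)$, with upper and lower Borel subgroups $B_n=T_nU_n$ and $\bar B_n$, and long Weyl element $w_n$. We embed $G_n$ in $G_{n+1}$ by $h\mapsto\diag(h,1)$. Put $b_n=\lfloor n^2/4\rfloor$. Put $\delta_n=0$ for $n$ odd and $\delta_n=-\frac12$ for $n$ even. The letter $\ell$ denotes a prime different from $p$.

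Our base rings $R$ are completed tensor products over $\cO$ of rings of Hida families and copies of $\cO[[1+p\bZ_p]]$. By geometric irreducibility, $R[1/p]$ is a normal domain. We work on $\Spec R[1/p]$, and products of such spaces are formed with completed tensor products. Points are $\bar\bQ_p$-points, \emph{dense} means Zariski dense, \emph{general} means outside a proper closed subset, and a \emph{meromorphic function} is an element of the fraction field.

\subsection{Nested representations and their critical values}
Let $\tau=\tau_1\boxplus\dots\boxplus\tau_r$ be an isobaric representation of $G_n(\bA)$ whose cuspidal constituents $\tau_i$ are essentially tempered at every place. We call $\tau$ \emph{nested of type} $(u_1>\dots>u_n)\in\bZ^n$ if the parameter of $\tau_\infty$ restricts to $\bigoplus_iz^{u_i}\bar z^{u_{n+1-i}}$ on $\bC^\times$. It is \emph{pure} if $u_i+u_{n+1-i}$ is independent of $i$. It is \emph{ordinary} if the supercuspidal support of $\tau_p$ consists of characters $\xi_1,\dots,\xi_n$ with $\val_p\xi_i(p)=-u_i$. In that case $\hat\xi_i(a)=\xi_i(a)a^{u_i}$ is a unit-valued character of $\bQ_p^\times$. For $n$ odd, put $\epsilon(\tau)=\omega_{\tau_\infty}(-1)(-1)^{\sum u_i}$, where $\omega$ is the central character. Each two-dimensional summand of the parameter of $\tau_\infty$ contributes $-1$ to $\epsilon(\tau)$.

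Let $\tau,\sigma$ be ordinary and nested, of ranks $n,n'$, types $u,v$ and characters $\xi,\xi'$. The pair is \emph{critical} if for all $i,j$ exactly one of $u_i+v_j$ and $u_{n+1-i}+v_{n'+1-j}$ is $\geq1$. For a critical pair, put
\begin{equation}\label{eq:E}
 E_\infty=\prod_{u_i+v_j\geq1}(\sqrt{-1})^{-u_i-v_j}\,\Gamma_\bC(u_i+v_j),\qquad
 E_p=\prod_{u_i+v_j\geq1}\gamma(0,\xi_i\xi'_j,\psi_p)^{-1},
\end{equation}
and $D(\tau\times\sigma)=E_\infty E_p\,L^{\{p,\infty\}}(0,\tau\times\sigma)$. This is finite, since criticality prevents a constituent of $\tau$ from being dual to a twist of a constituent of $\sigma$. For any pair, put
\[
 e^+_\ell=L_\ell(0,\tau\times\sigma)^{-1},\qquad
 e^-_\ell=\epsilon_\ell(0,\tau\times\sigma,\psi_\ell)^{-1}L_\ell(1,\tau^\vee\times\sigma^\vee)^{-1}.
\]
All these quantities are multiplicative in the constituents. If $\tau,\sigma$ are pure, the point $0$ corresponds to $s_0=\frac12(u_1+u_n+v_1+v_{n'})$ in the unitary normalization. Temperedness and \cite{JS81,Sha} give:
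\begin{enumerate}[label=(N\arabic*),leftmargin=3em]
\item $E_p\neq0$ unless some $\xi_i\xi'_j$ equals $|\cdot|_p$, and $L^{\{p,\infty\}}(0,\tau\times\sigma)\neq0$ if $s_0\geq1$.
\item $e^+_\ell\neq0$ if $s_0>0$, and $e^-_\ell\neq0$ if $s_0<1$. At unramified $\ell$, $e_\ell^+\neq0$ unless $s_0=0$, and $e_\ell^-\neq0$ unless $s_0=1$.
\end{enumerate}
A pair of ranks $(n+1,n)$ \emph{interlaces} if $u_i+v_j\geq1$ exactly when $i+j\leq n+1$. Such a pair is critical.

\subsection{Hida families and their twists}
Let $\sW$ be the space of characters of $\cG$, and $\sW^0$ its identity component. A \emph{block} of rank $1$ is a component $\sW'$ of $\sW$, for some $U^p$. A block of rank $2$ (resp.\ $4$) is a product $\sC\times\sW'$, with $\sC$ a Hida family on $\GL(2)$ (resp.\ $\GSp(4)$). The group $\sW^0$ acts on each block by twisting. We identify a classical point of a block with the representation
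\[
\begin{array}{ll}
 \chi|\cdot|^k&\text{of type }(k),\\[.3ex]
 \pi_x\otimes\chi|\cdot|^{k+\frac{l+3}{2}}&\text{of type }(k+l+1,\,k+2),\\[.3ex]
 \Pi^{\GL}_x\otimes\chi|\cdot|^{k+\frac{l_1+l_2-3}{2}}&\text{of type }(k+l_1+l_2-3,\,k+l_1-1,\,k+l_2-2,\,k).
\end{array}
\]
Here $\Pi_x^{\GL}$ is the transfer to $G_4$ given by Arthur's classification \cite{GT}. It is either cuspidal or a sum of two cuspidal representations of $G_2$. We use the following known facts.
\begin{enumerate}
\item[--] These representations are pure, nested and ordinary. Their unramified Hecke polynomials and their characters $\hat\xi_i$ are interpolated over the block (see \cite[\S3.3.2]{Liu24} for the $\xi_i$).
\item[--] In rank $1$ and $2$, the classical points of any prescribed type are dense. In rank $4$, the classical points of sufficiently regular weight are dense \cite{Hid02}.
\item[--] Each classical point has a $p$-adic Galois representation. At every $\ell$ it is pure and compatible with the local Langlands correspondence \cite[Theorem~2.1.1]{BLGGT}. Its semisimplification at $p$ corresponds to $\bigoplus\hat\xi_i$ \cite[Theorem~2.4]{Tho}.
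\end{enumerate}

\begin{prop}\label{prop:tame}
\begin{enumerate}
\item On a block, the restriction to inertia of the parameter at $\ell$ and its conductor are constant. On a product of two blocks, $e^\pm_\ell$ is interpolated by a regular function, which vanishes identically on no orbit of $\sW^0$ acting on either factor.
\item Suppose the blocks have ranks $4$ and $2$, and let $Z$ be a critical classical point or a prime divisor of their product. For each $\ell$, one of $e^+_\ell|_Z$ and $e^-_\ell|_Z$ is nonzero. Each of them is nonzero for infinitely many $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By density, the Galois representations on a block glue to a continuous pseudocharacter. It is the trace of a semisimple representation over the fraction field of a finite Galois extension $R'$ of the base ring. The image spans a finite $R'$-module, so Grothendieck's monodromy theorem gives a Weil--Deligne representation at $\ell$. After enlarging $R'$, its Frobenius semisimplification is $\bigoplus_i\mathrm{Sp}_{m_i}(r_i\otimes\mathrm{unr}(a_i))$, with $r_i$ of finite image and $a_i\in R'^\times$.

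Take a stable lattice over a valuation ring centered above a classical point. Its reduction is a successive extension of the constituents of the Galois representation at that point, so it is pure. By Saha's theorem \cite{Sah}, a pure specialization of a Weil--Deligne representation over a domain has the same decomposition, with the $a_i$ specialized. This proves the first assertion. It also shows that for two blocks the inverse $L$-factors are products of terms $1-c(a_ia'_j)^{\pm1}$, and the $\epsilon$-factor is a constant times a monomial in the $a_i,a'_j$. These functions are Galois invariant at classical points, so they descend.

Twisting multiplies all the $a_i$ by a nonconstant function $X$ on $\sW^0$. Now $e_\ell^+$ is a polynomial in $X$, and $e_\ell^-$ is a unit times a polynomial in $X^{-1}$, both polynomials having constant term $1$. This gives the last assertion.

(2) Suppose $e^+_\ell|_Z=0$ for almost all $\ell$. By Chebotarev's theorem, every element of the Galois group has the eigenvalue $1$ on the tensor product along $Z$. Restricting to a decomposition group at $p$, we get
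\begin{equation}\label{eq:Cheb}
 \prod_{i,j}\big(1-\hat\xi_i\hat\xi'_j(a)\big)\Big|_Z=0\qquad\text{for all }a\in\bQ_p^\times.
\end{equation}
For $e^-_\ell$, the same holds with $\hat\xi_i\hat\xi_j'(a)$ divided by $a|a|_p$.

Let $Z$ be a critical point. By (N2), it remains only to exclude \eqref{eq:Cheb} when $s_0=0$, and its variant when $s_0=1$. In these cases criticality gives $u_i+v_j\neq s_0$ for all $i,j$. So the product is nonzero for $a\neq1$ close to $1$.

Let $Z$ be a prime divisor, and let $\sW^0$ act on the block of rank $2$. If $Z$ is stable, no $e^\pm_\ell$ vanishes on it, by (1). Otherwise no nonzero invariant function vanishes on $Z$, because $\sW^0$ is connected. The resultant in $X$ of the two polynomials above is invariant. It is nonzero, since by temperedness the polynomials have no common root at a classical point. The product in \eqref{eq:Cheb} at $a=p$ is also invariant. It is nonzero, since $\hat\xi_1'(p)$ and $\hat\xi'_2(p)$ are nonconstant on a Hida family on $\GL(2)$ (their complex absolute values vary with the weight). This proves both claims.
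\end{proof}

\subsection{Some previous results on $L$-values}
For $\alpha,\beta$ of rank $2$ and types $u,v$, we say that $\alpha$ \emph{dominates} $\beta$ if $u_1+v_2\geq1$ and $u_2+v_1\leq0$. In a critical pair, one member dominates the other.

\begin{thm}[{\cite{Hid88}, \cite[Theorem~A]{CH}}]\label{thm:Hida}
On a product of two blocks of rank $2$ there is a meromorphic function which, at each classical point $(\alpha,\beta)$ with $\alpha$ dominating $\beta$, is regular and takes the value $D(\alpha\times\beta)/\Omega(\alpha)$. Here $\Omega(\alpha)\in\bC^\times$ is the period of \cite{CH}. It depends only on the ordinary newform of which $\alpha$ is a twist.
\end{thm}

The tame part of the twist is absorbed in the family of $\beta$. See \cite[Theorem~4.1.2]{Liu24} for the translation to the present normalization; there the period is written $(-2i)^{l+1}\mathbf P(f,f)$.

\begin{prop}\label{prop:nonvan}
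Let $\alpha$ be a classical point of a block.
\begin{enumerate}
\item If $\alpha$ has rank $2$, then $D(\alpha\times\chi)\neq0$ for all but finitely many $\chi$ critical for $\alpha$ in any block of rank $1$.
\item If $\alpha$ has rank $4$, there is a block of rank $1$ which, for every finite set $S$ of primes $\ell$, contains a critical $\chi$ with $D(\alpha\times\chi)\prod_{\ell\in S}e^+_\ell e^-_\ell\neq0$.
\item If $\alpha$ has rank $2$, there is a block of rank $2$ in which $D(\alpha\times\sigma)\neq0$ for general critical $\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) This is Rohrlich's theorem at the center, and follows from (N1) and the functional equation elsewhere; see \cite[Theorem~13.5]{Kat}.

(2) If $l_1>l_2$, some critical type has $s_0=\frac{l_1-l_2+1}{2}\geq1$. A general $\chi$ of this type works, by (N1) and Proposition~\ref{prop:tame}. If $\alpha$ is not cuspidal, use (1). Otherwise $s_0=\frac12$, so all $e_\ell^\pm$ are nonzero. By \cite{RY}, a unitary cuspidal representation of $G_4(\bA)$ has a twist of conductor prime to $p$ with nonzero central value. Apply this after a first twist making all the $\xi_i$ ramified, so that $E_p\neq0$.

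(3) By Theorem~\ref{thm:Hida}, it suffices to find one nonzero value for each of the two relative positions that occurs. By (N1), any block will do, except when $\alpha$ has weight $3$ and dominates. In that case, take an imaginary quadratic field $K$ in which $p$ splits and over which $\alpha$ stays cuspidal. Take a Hecke character $\eta$ of $K$, highly ramified above $p$, whose automorphic induction is dominated by $\alpha$. By \cite{Roh}, there is a finite order character $\eta'$, unramified above $p$, with $L(0,\alpha_K\otimes\eta\eta')\neq0$. The induction of $\eta\eta'$ is a twist of an ordinary newform. Take a block through it.
\end{proof}

\subsection{Review of Hida theory for $\GL(n)$}
A \emph{family} of rank $n$ is a product of blocks whose ranks add up to $n$, where only the first may have rank $4$ and only the last may have rank $1$. Its classical points are the sums $\tau=\alpha_1\boxplus\dots\boxplus\alpha_r$ of classical points such that the type of $\alpha_{i+1}$ lies strictly between the two middle entries of the type of $\alpha_i$. They are ordinary and nested, and they are dense. Each family is equipped with a sign $\epsilon$. For $n$ odd it is the constant value of $\epsilon(\tau)$, and for $n$ even it may be chosen freely.

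Let $R$ be the base ring. Let $S$ be a finite set of at least two primes $\ell$, containing those at which the family ramifies. Let $K^p_m$ be the principal congruence subgroup of level $\prod_{\ell\in S}\ell^m$, and $\Iw\subset G_n(\bZ_p)$ the upper Iwahori subgroup. Put
\[
 X_n(K)=G_n(\bQ)\backslash G_n(\bA)/\bR_{>0}\SO(n)K,\qquad
 T^+=\{t\in T_n(\bQ_p):tU_n(\bZ_p)t^{-1}\subset U_n(\bZ_p)\}.
\]
With $\rho_i=\frac{n+1}{2}-i$, define $\mu:T_n(\bQ_p)\to R^\times$ by $\mu_i(a)=\hat\xi_i(a)(a|a|_p)^{\delta_n-\rho_i}$. Let $\cC$ be the module of continuous functions $f:\bar B_n(\bQ_p)\Iw\to R$ with $f(bg)=\mu(b)f(g)$, extended by zero to $G_n(\bQ_p)$. Its dual $\cD$ is the module of $R$-valued measures on $U_n(\bZ_p)$. An element $\delta\in\Iw\,T^+\Iw$ acts on $\cD$ as the transpose of right translation by $\delta^{-1}$ followed by restriction to $\bar B_n(\bQ_p)\Iw$. This gives Hecke operators $U_t=\sum_uut$ on the cohomology of $\cD$, where $u$ runs over $U_n(\bZ_p)/tU_n(\bZ_p)t^{-1}$.

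At a classical point, $\mu=\lambda\mu^\sm$, where $\lambda_i=u_i+\delta_n-\rho_i$ is a dominant weight and $\mu^\sm$ is smooth. Realize the algebraic representation $V_\lambda$ on polynomial functions with $v(bg)=\lambda(b)v(g)$. Put $\cH^*=\varinjlim_KH^*(X_n(K),V_\lambda^\vee)$. Let $\phi$ be a function supported on $\bar B_n(\bQ_p)\Iw$ in the normalized induction $\Ind_{\bar B_n}^{G_n}(\xi|\cdot|^{\delta_n})$. The map $v\mapsto v\phi$ sends $V_\lambda$ to $\cC[1/p]$. So a class $c$ with coefficients in $\cD$ gives a class $c(\phi)\in\cH^*$. Let $\phi_0$ be the function $\phi$ equal to $1$ on $U_n(\bZ_p)$.

\begin{prop}\label{prop:control}
\begin{enumerate}
\item The ordinary part of $R\Gamma(X_n(K^p_m\Iw),\cD)$ is represented by a bounded complex $C_m$ of finite free $R$-modules, compatibly with base change. The Hecke operators act on it up to homotopy.
\item At a classical point, $c\mapsto c(\phi_0)$ identifies $H^*(C_m\otimes_R\bC)$ with the part of $\cH^*$ fixed by $K^p_mU_n(\bZ_p)$ on which $T_n(\bZ_p)$ acts by $\mu^\sm$ and the $\mu^\sm(t)^{-1}U_t$ have unit eigenvalues.
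\item If $U_tc=c$, then $c(ut\phi_0)=ut\cdot c(\phi_0)$ for $u\in U_n(\bZ_p)$.
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (2) are Hida's control theorem \cite{Hid98}; we recall the mechanism. Let $t=\diag(p^{n-1},\dots,1)$. On the cochains of a finite triangulation, $\lim U_t^{r!}$ exists because $\cD$ is profinite. The element $t$ is topologically nilpotent on measures of total mass zero. Hence the ordinary summand is finite modulo the maximal ideal, and so it is finite free. The ordinary part does not change when $\Iw$ is replaced by the group of matrices that are upper triangular modulo $p^r$. For $r$ large this group acts on $\phi_0$ by a character. The kernel of $\cD\to V_\lambda^\vee$ consists of measures of total mass zero, so it has no ordinary cohomology.

For (3), equivariance under $\Iw$ is clear. For $v\in V_\lambda$, evaluate $c=\sum_uut\,c$ on $v\cdot t\phi_0$. The function $(ut)^{-1}t\phi_0$ vanishes on $U_n(\bZ_p)$ unless $u$ is in the trivial coset. The remaining term is $t\cdot c(\phi_0)$ evaluated at $v$.
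\end{proof}

For an $R[1/p]$-algebra $R'$, let $M_m(R')\subset H^{b_n}(C_m\otimes_RR')$ be the module of \emph{eigenclasses}. On these, the spherical Hecke operators outside $S\cup\{p\}$ act as on the family $\tau|\det|^{\delta_n}$, each $U_t$ acts by $1$, and $\pi_0(G_n(\bR))$ acts by $\epsilon$. The group $G_n(\bQ_S)$ acts on $M(R')=\varinjlim_mM_m(R')$.

\subsection{Eisenstein classes}\label{sec:Eis}
Let $\tau=\boxplus\tau_i$ be a classical point of a family, with the cuspidal $\tau_i$ ordered by weakly decreasing exponent. Let $I=\otimes I_v$ be the normalized induction of $\bigotimes\tau_i|\det|^{\delta_n}$. Each $I_v$ is a standard module. So it has a unique Whittaker functional up to scalars, and the map to Whittaker functions is injective \cite{JS83}. Since $\tau$ is nested, $I_\infty$ is irreducible by Speh's criterion \cite{Moe}, and no two $\tau_i$ are twists of each other. Therefore the Eisenstein series is holomorphic at $I$. Its Whittaker coefficient is a product of Jacquet integrals divided by the partial $L$-values $L(1,\tau_i\times\tau_j^\vee)$, $i<j$, and so is nonzero \cite{Sha}. We form Whittaker functions with $\psi$ for $n$ odd, and with $\psi^{-1}$ for $n$ even.

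\begin{prop}\label{prop:Eis}
The generalized eigenspace of $\tau|\det|^{\delta_n}$ in $\cH^q$ vanishes for $q<b_n$. There are a nonzero map $\jmath:\Ind_{\bar B_n}^{G_n}(\xi|\cdot|^{\delta_n})\to I_p$ and a $G_n(\bQ_S)$-isomorphism $c\mapsto f_c$ from $M(\bC)$ to $I_S$, such that for all $\phi$ as above, $c(\phi)$ is the class of the Eisenstein form
\[
 \omega_\infty\otimes\jmath(\phi)\otimes f_c\otimes f^{\mathrm{sph}}.
\]
Here $\omega_\infty$ is a cocycle spanning the $\epsilon$-part of $H^{b_n}(\fg_n,\bR_{>0}\SO(n);I_\infty\otimes V_\lambda^\vee)$.
\end{prop}

\begin{proof}
By \cite[Theorem~18]{Fra}, \cite{FS} and \cite{JS81}, the generalized eigenspace is computed by the space $\cA$ of automorphic forms with the cuspidal support of $I$. No residual representation of a Levi subgroup has this support \cite{MW89}, and no nontrivial permutation fixes the $\tau_i$. So Franke's filtration \cite[Theorem~14]{Fra} has one step, and $\cA$ is the space of derivatives of the Eisenstein series. It is induced from $\bigotimes\tau_i|\det|^{\delta_n}\otimes\Sym(\fa)$, where $\fa$ is the Lie algebra of the split center of the Levi subgroup modulo that of $G_n$.

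Apply \cite[III.3.3]{BW}. Let $n_i$ be the rank of $\tau_i$. Since $\tau$ is nested, the relevant Kostant representative has length $\frac12\sum_{i<j}n_in_j$. The cohomology of $\fa$ in $\Sym(\fa)$ is $\bC$, in degree $0$. So the cohomology of $\cA$ starts in degree $\frac12\sum_{i<j}n_in_j+\sum b_{n_i}=b_n$, and in that degree it equals the cohomology of $I\subset\cA$. The same formula for $I_\infty$ shows that the $\epsilon$-part is a line.

The $\xi_i$ are distinct, so the Jacquet module of $I_p$ is multiplicity free. The equality $\xi_j=\xi_i|\cdot|_p$ forces $j<i$. Hence $\xi|\cdot|^{\delta_n}$, in the given order, occurs in the Jacquet module of the generic constituent \cite{Zel}. Bernstein's second adjointness gives $\jmath$. As $\phi_0$ generates the principal series, $\jmath(\phi_0)\neq0$. By Casselman's canonical lifting, $\jmath(\phi_0)$ spans the $U_n(\bZ_p)$-fixed vectors with $U_t=\mu^\sm(t)$ for all $t\in T^+$. Now Proposition~\ref{prop:control}(2) gives the formula for $\phi_0$. Part (3) extends it to the functions $ut\phi_0$, which span all $\phi$.
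\end{proof}

The Whittaker functional on $I_p$ is nonzero on the image of $\jmath$. We factor the global Whittaker functional as follows. At $\infty$, the functional and $\omega_\infty$ are fixed in terms of $(\tau_\infty,\epsilon)$ alone. At $p$, its composite with $\jmath$ is the Jacquet integral. Outside $S\cup\{p,\infty\}$, it is $1$ on $f^{\mathrm{sph}}$. This determines the Whittaker function $W_c$ of $f_c$ on $G_n(\bQ_S)$.

Fix a \emph{surjective} map $\varepsilon:S\to\{+,-\}$. Let $\wh(c)$ be the value of $W_c$ at the element whose $\ell$-component is $1$ if $\varepsilon(\ell)=+$, and $w_n$ if $\varepsilon(\ell)=-$. We extend $\wh$ linearly to fields containing $\bC$.

\begin{prop}\label{prop:DVR}
Let $O\supset R$ be a discrete valuation ring dominating the local ring at a classical point, with residue field $k_O$. Some $c\in M(O)$ has reduction $\bar c$ with $\wh(\bar c)\neq0$, in any given compositum of $k_O$ and $\bC$.
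\end{prop}

\begin{proof}
The conductors are bounded, so for some $m$ we have $M_m(\bC)\neq0$ at every classical point. By generic freeness, $M_m(\mathrm{Frac}\,R)\neq0$. Put $H=H^{b_n}(C_m\otimes O)$, and let $\varpi$ be a uniformizer. The module $H[\varpi]$ is a quotient of $H^{b_n-1}(C_m\otimes k_O)$, which does not contain our eigensystem by Proposition~\ref{prop:Eis}. So some $O$-linear combination $T$ of Hecke operators has eigenvalue $1$ on the family and kills the torsion of $H$.

Thus $M_m(O)$ is free and nonzero. It is also saturated: if $c=\varpi c'$ is an eigenclass, then $Tc'$ is an eigenclass and $c=\varpi Tc'$. Since $H/\varpi H$ injects into $H^{b_n}(C_m\otimes k_O)$, a basis vector of $M_m(O)$ has nonzero reduction. The Whittaker function of this reduction is nonzero, so a translate under $G_n(\bQ_S)$ has the required property.
\end{proof}

\section{Modular symbols for $\GL(n+1)\times\GL(n)$}\label{sec:symbols}

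In this section, $\tau$ and $\sigma$ vary in families of ranks $n+1$ and $n$. Objects attached to $\sigma$ carry a prime. We fix $S,\varepsilon,m$, and write $\psi$ for the additive character used on $G_{n+1}$.

\subsection{Test vectors at the primes in $S$}
We use Howe vectors. For $\ell\in S$, let $K(\ell^m)$ be the principal congruence subgroup, $d=\diag(\ell^{-mn},\dots,\ell^{-m},1)$, and
\[
 J^+_\ell=d\,U_{n+1}(\bZ_\ell)K(\ell^m)\,d^{-1},\qquad \theta^+_\ell(g)=\psi_\ell\Big(\sum_ig_{i,i+1}\Big).
\]
Then $\theta_\ell^+$ is a character of the pro-$\ell$ group $J_\ell^+$. Let $(J^-_\ell,\theta^-_\ell)$ be the image of $(J_\ell^+,(\theta_\ell^+)^{-1})$ under $g\mapsto{}^tg^{-1}$. Let $\pr^\pm$ be the projector onto the $(J_\ell^\pm,\theta_\ell^\pm)$-isotypic vectors. For a proper nonzero subspace $\fv$, let $N_\fv\subset G_{n+1}$ be the unipotent radical of its stabilizer. Write
\[
 Z_v(s,W,W')=\int_{U_n(\bQ_v)\backslash G_n(\bQ_v)}W(h)W'(h)|\det h|^s\,dh.
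\]
Since $\delta_{n+1}+\delta_n=-\frac12$, this equals $L_v(s,\tau\times\sigma)$ for normalized spherical vectors of $I_v$ and $I'_v$.

\begin{prop}\label{prop:Howe}
\begin{enumerate}
\item There is a constant $r\in\bQ^\times$ such that, for Whittaker functions $W,W'$ of $I_\ell,I_\ell'$ of level $\ell^m$,
\begin{align*}
 Z_\ell(s,\pr^+W,W')&=r\,W(1)W'(1),\\
 Z_\ell(s,\pr^-W,W')&=r\,\omega_{\sigma_\ell}(-1)^n\,\gamma_\ell(s,\tau\times\sigma,\psi_\ell)^{-1}\,W(w_{n+1})W'(w_n).
\end{align*}
\item Let $\fv\subset\bQ_\ell^{n+1}$. If $\fv\subset\bQ_\ell^n$, then $\theta_\ell^+$ is nontrivial on $J_\ell^+\cap N_\fv$. If $\fv$ contains the last basis vector $e_{n+1}$, then $\theta_\ell^-$ is nontrivial on $J_\ell^-\cap N_\fv$.
\end{enumerate}
\end{prop}

\begin{proof}
The statements for $-$ follow from those for $+$, by $g\mapsto{}^tg^{-1}$ and the local functional equation \cite{JPSS}.

(1) We have $J_\ell^+=(J_\ell^+\cap U_{n+1})(J_\ell^+\cap\bar B_{n+1})$, and the second factor lies in $K(\ell^m)$. So $(\pr^+W)(1)=W(1)$. It remains to show that $\pr^+W$ is supported, on $G_n$, in $U_n(J_\ell^+\cap\bar B_n)$. After conjugating by $d$, we may assume that $d=1$ and that $\psi_\ell$ has conductor $\ell^m\bZ_\ell$. Suppose $(\pr^+W)(h)\neq0$. Comparing left and right translation by the last column of $U_{n+1}(\bZ_\ell)$ gives $\psi_\ell((hy)_n)=\psi_\ell(y_n)$ for all $y\in\bZ_\ell^n$. So the last row of $h$ is $(0,\dots,0,1)$ modulo $\ell^m$, and $h\in U_nG_{n-1}(K(\ell^m)\cap G_n)$. Repeat with $G_{n-1}$, and so on.

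(2) Conjugate by $d$ as before. Let $\bar\fv\subset\mathbb F_\ell^n$ be the reduction of $\fv\cap\bZ_\ell^{n+1}$, and let $i\leq n$ be the last coordinate not vanishing on $\bar\fv$. Choose $y\in\fv\cap\bZ_\ell^{n+1}$ with $y_i$ a unit. Choose an integral linear form $f$ that kills $\fv$ and lifts the $(i+1)$-st coordinate. Then $1+\ell^{m-1}y\otimes f$ lies in $J_\ell^+\cap N_\fv$, and $\theta_\ell^+$ takes on it the value $\psi_\ell(\ell^{m-1}y_i)\neq1$.
\end{proof}

\subsection{Lifting to cohomology with compact support}
Let $(J,\theta)=\prod_{\ell\in S}(J_\ell^{\varepsilon(\ell)},\theta_\ell^{\varepsilon(\ell)})$. Let $K=K_pJ\prod_{\ell\notin S}G_{n+1}(\bZ_\ell)$, with $K_p\subset\Iw$ open. This group is neat. Let $\bar X$ be the Borel--Serre compactification of $X=X_{n+1}(K)$. Fix $g_p\in G_{n+1}(\bQ_p)$. For a small enough level $K'$, we have a map
\[
 \iota:Y=G_n(\bQ)\backslash G_n(\bA)/\SO(n)K'\longrightarrow X,\qquad h\longmapsto hg_p,
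\]
along which the local system $\theta$ is trivial. The manifold $Y$ is oriented, of dimension $b_{n+1}+b_n$.

For $\fv\subset\bQ^{n+1}$ and $g\in G_{n+1}(\bA_f)$, call $(\fv,g)$ \emph{degenerate} if $\theta$ is nontrivial on $J\cap g^{-1}N_\fv(\bQ_S)g$. The faces of $\bar X$ are indexed by classes of pairs $(P,g)$, with $P$ a rational parabolic subgroup. Let $\partial_0$ be the union of the faces for which $P$ stabilizes some $\fv$ with $(\fv,g)$ degenerate. It is closed.

\begin{prop}\label{prop:lift}
\begin{enumerate}
\item For $\cF=\cD$ or $V_\lambda^\vee$, the map $H^*_c(\bar X-\partial_0,\cF\otimes\theta)\to H^*(X,\cF\otimes\theta)$ is bijective.
\item The map $\iota:Y\to\bar X-\partial_0$ is proper. With \textup{(1)}, this gives a map
\[
 \iota^\natural:R\Gamma(X,\cF\otimes\theta)\longrightarrow R\Gamma_c(Y,\iota^*\cF),
\]
functorial in $\cF$ and in $K_p$.
\item Let $\omega$ be a closed $V_\lambda^\vee\otimes\theta$-valued form of uniform moderate growth on $X$. Then $\iota^*\omega$ is rapidly decreasing. For every closed $V_\lambda$-valued form $\omega'$ of moderate growth on $Y$,
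\[
 \int_Y\iota^\natural[\omega]\cup[\omega']=\int_Y\iota^*\omega\wedge\omega'.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) A face in $\partial_0$ is fibered in compact tori $\Gamma\backslash N_\fv(\bR)$, where $\Gamma=N_\fv(\bQ)\cap gKg^{-1}$ and $(\fv,g)$ is degenerate. By strong approximation, some $\gamma\in\Gamma$ acts on $\cF\otimes\theta$ as $\zeta\gamma_p$, where $\zeta\neq1$ is a root of unity of order prime to $p$. The element $\gamma_p$ is unipotent on $V_\lambda^\vee$, and has $p$-power order on the finite quotients of $\cD$. So $\gamma-1$ is invertible on $\cF\otimes\theta$. As $\Gamma$ is abelian, $H^*(\Gamma,\cF\otimes\theta)=0$. Hence each face in $\partial_0$ has no compactly supported cohomology, and $H^*(\partial_0,\cF\otimes\theta)=0$.

(2) Cover $Y$ by finitely many sets $\mathfrak S\times\{h_f\}$, with $\mathfrak S$ a Siegel set for $B_n$. Divide $\mathfrak S$ according to the largest index $j\in\{0,\dots,n\}$ for which the diagonal part $a$ has $a_j\geq1$, with $j=0$ if there is none. The $j$-th piece maps into a Siegel set of $G_{n+1}$ for the Borel subgroup $B^{(j)}$ defined by the ordered basis
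\[
 e_1,\dots,e_j,\ e_{n+1},\ e_{j+1},\dots,e_n.
\]
If $a$ tends to infinity, so does $\diag(a,1)$ modulo scalars. Hence $Y\to X$ is proper. The closure of our Siegel set meets only the faces $(P,h_fg_p)$ with $P\supset B^{(j)}$. Every $\fv$ in the flag of $B^{(j)}$ lies in $\bQ^n$ or contains $e_{n+1}$, and $G_n$ preserves both conditions. Since $\varepsilon$ takes both values, Proposition~\ref{prop:Howe}(2) shows that all the pairs $(\fv,h_fg_p)$ are degenerate. So these faces lie in $\partial_0$.

(3) Let $\varphi$ be a smooth function on $G_{n+1}(\bQ)\backslash G_{n+1}(\bA)$ that is $(J,\theta)$-isotypic. Its constant term along $N_\fv$ is left invariant under $N_\fv(\bQ_S)$. Therefore
\begin{equation}\label{eq:const}
 \varphi_{N_\fv}(g_\infty g)=0\qquad\text{if $(\fv,g)$ is degenerate.}
\end{equation}
So, on each Siegel set in the proof of (2), the constant terms of $\varphi$ along all maximal parabolic subgroups containing $B^{(j)}$ vanish. If $\varphi$ has uniform moderate growth, it is then rapidly decreasing there \cite[\S I.2]{MW95}. This applies to the coefficients of $\omega$.

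Forms of uniform moderate growth compute the cohomology of $X$ \cite{Bor}. So does the subcomplex of special forms, which near a point of the face of $P$ are pulled back from an $N_P(\bR)$-invariant form on that face \cite[\S13]{GHM}. Write $\omega=\omega_0+d\eta$, with $\omega_0$ special and $\eta$ of uniform moderate growth. After averaging, both are $(J,\theta)$-isotypic. Near a point of $\partial_0$, the form $\omega_0$ equals its constant term along some degenerate $N_\fv$, so it vanishes by \eqref{eq:const}. Thus $\iota^*\omega_0$ has compact support and represents $\iota^\natural[\omega]$. The forms $\iota^*\eta$ and $\iota^*d\eta$ are rapidly decreasing, so Stokes' theorem gives $\int_Y\iota^*d\eta\wedge\omega'=0$.
\end{proof}

\subsection{The $p$-adic pairing and its interpolation formula}
Put $e^\varepsilon=\prod_{\ell\in S}e_\ell^{\varepsilon(\ell)}$ and $D^\varepsilon=e^\varepsilon D$.

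\begin{thm}\label{thm:pairing}
Suppose the signs of the two families satisfy $\epsilon\epsilon'=(-1)^{n+1}$. For every algebra $R'$ over the ring of their product there is a bilinear pairing $\cP:M_m(R')\times M'_m(R')\to R'$, compatible with change of $R'$, such that at each interlacing classical point
\begin{equation}\label{eq:pairing}
 \cP(c,c')=a(\tau_\infty,\sigma_\infty)\,\wh(c)\wh(c')\,D^\varepsilon(\tau\times\sigma).
\end{equation}
The constant $a(\tau_\infty,\sigma_\infty)$ is nonzero and depends only on the archimedean components.
\end{thm}

\begin{proof}
Let $\bar B=\bar B_{n+1}\times\bar B_n$, and embed $G_n$ diagonally in $G_{n+1}\times G_n$. By \cite[Lemma~1.1]{LLSS} and its proof, there is $z\in(G_{n+1}\times G_n)(\bZ)$ such that $(b,h)\mapsto bzh$ is an open immersion of $\bar B\times G_n$. Choose a compact open $K_0\subset G_n(\bZ_p)$ with $zK_0z^{-1}\subset\Iw\times\Iw'$. Define
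\[
 \Theta(bzhz^{-1})=(\mu\otimes\mu')(b)\qquad(b\in\bar B(\bQ_p),\ h\in K_0),
\]
and $\Theta=0$ elsewhere. This function is continuous, since its support is compact open modulo $\bar B$. Integration of $\Theta$ is a $zK_0z^{-1}$-invariant pairing on $\cD\times\cD'$.

Map $Y$ to $X_{n+1}\times X_n$ by $h\mapsto hz^{-1}$. Apply $\prod_\ell\pr^{\varepsilon(\ell)}$ and $\iota^\natural$ to the first class, and pull back the second. Take their cup product using $\Theta$, and integrate over $Y$. These operations are defined in the derived category, and $C_m\otimes C'_m$ is finite free. So they give a map of complexes from $C_m\otimes C_m'$ to the base ring placed in degree $\dim Y$. Its base changes define $\cP$, up to a constant fixed below.

At an interlacing point, the branching law gives a $G_n$-invariant vector $v_0\in V_\lambda\otimes V_{\lambda'}$, which we normalize by $v_0(z)=1$. Then $\Theta=z\cdot(v_0\phi_1)$, where $\phi_1$ is the smooth section supported on $\bar BzK_0$ and equal to $1$ on $zK_0$. By Propositions~\ref{prop:Eis} and~\ref{prop:lift}, $\cP(c,c')$ is the integral over $Y$ of the product of the two Eisenstein forms, with $p$-component $(\jmath\otimes\jmath')\phi_1$, contracted with $v_0$. Up to a rational volume, it is therefore the value at $s=0$ of a finite sum of entire functions
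\[
 \int_{G_n(\bQ)\backslash G_n(\bA)}\varphi(h)\varphi'(h)|\det h|^s\,dh,
\]
where $\varphi,\varphi'$ are Eisenstein series and $\varphi$ is $(J,\theta)$-isotypic.

The mirabolic subgroup of $G_{n+1}$ preserves $\bQ^n$. By \eqref{eq:const}, the restriction of $\varphi$ to it is cuspidal. So $\varphi(h)=\sum_{\gamma\in U_n(\bQ)\backslash G_n(\bQ)}W_\varphi(\gamma h)$, as for a cusp form \cite{Cog}. For $\mathrm{Re}\,s\gg0$ the integral unfolds to $\prod_vZ_v(s)$; absolute convergence follows from the gauge estimate for $W_\varphi$ and the moderate growth of $\varphi'$. We evaluate the factors.

By Proposition~\ref{prop:Howe}, the finite places other than $p$ contribute $\wh(c)\wh(c')\,e^\varepsilon L^{\{p,\infty\}}(0,\tau\times\sigma)$ at $s=0$, up to a sign and a rational constant.

At $p$, we use the main theorem of \cite{LLSS}. It states that the open orbit integral $\int_{G_n(\bQ_p)}\phi_1(zh)|\det h|^sdh$ equals
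\[
 \prod_{j<i,\ i+j\leq n+1}\xi_i\xi_j'(-1)\cdot\prod_{i+j\leq n+1}\gamma(s,\xi_i\xi_j',\psi_p)\cdot Z_p(s).
\]
This is proved in an open range of unramified twists of the characters. The $\phi_1$ form a flat family of sections, so the identity extends to all twists by meromorphic continuation. The open orbit integral is the volume of $K_0$. So $Z_p(0)$ is $E_p$, up to a sign and this volume.

The signs met so far, including those from replacing $\psi$ by $\psi^{-1}$, are products of the $\xi_i(-1)$, the $\xi'_j(-1)$, and values of central characters at $-1\in\bQ_\ell^\times$. Now $\xi_i(-1)=(-1)^{u_i}\hat\xi_i(-1)$, and $\hat\xi_i(-1)$ and these central values are constant in the family. So the total sign is a constant times a function of the types. We divide $\cP$ by the constants, and put the function of the types into $a$.

At $\infty$, the integrals are holomorphic at $s=0$ because the pair is critical. Their sum is the archimedean modular symbol evaluated on $(\omega_\infty,\omega_\infty')$. For irreducible generic cohomological representations with interlacing weights, this symbol is a nonzero pairing on $H^{b_{n+1}}\times H^{b_n}$. This is proved in \cite{Sun} in the essentially tempered case, and in \cite{JLS} in general. The group $\mathrm O(n)$ acts on the orientation of $\fg_n/\mathfrak{so}(n)$ by $\det^{n+1}$. So the pairing is supported on the line where $\epsilon\epsilon'=(-1)^{n+1}$, and its value on $(\omega_\infty,\omega'_\infty)$ is nonzero. Dividing this value by $E_\infty$ gives $a$.
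\end{proof}

\section{Four-variable $p$-adic $L$-functions for $\GSp(4)\times\GL(2)$}

\subsection{The setup}\label{sec:setup}
Let $\fX=\sC_2\times\sW^0$ and $\fY_0=\sC_1\times\sW^0$, and let $\fY$ be a component of $\sC_1\times\sW$. Their points are denoted $\Pi,\pi_0,\pi$. If $\Pi=(x_2,1)$ and $\pi=(x_1,\kappa)$, then $D(\Pi\times\pi)=D(\kappa,x)$. A critical pair $(\Pi,\pi)$ of types $v,u$ lies in the region (A), (D) or (F) according as $u_1+v_j\geq1$ for $4$, $3$ or $2$ values of $j$. In these cases put $d=2$, $1$, $0$, and
\[
 \Phi(\Pi,\pi)=D(\Pi\times\pi)/\Omega(\pi)^d.
\]

For $\star=\rD,\rF$, call a classical point $\Pi$ \emph{$\star$-good} if the $\pi_0$ in the region $(\star)$ with $D(\Pi\times\pi_0)\neq0$ are dense in $\fY_0$. This condition is invariant under twisting by classical points of $\sW^0$. Let $\sS_\rA=\sS_\rD$ be the set of D-good points of $\sC_2$, and $\sS_\rF$ the set of points that are both D-good and F-good.

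The type $(-v_4,-v_2)$ lies in the region (D) and has $s_0=\frac{l_2-2}{2}$. If $l_1>l_2$, the type $(-v_3,-v_3-1)$ lies in the region (F) and has $s_0=\frac{l_1-l_2}{2}$. By (N1), $\Pi$ is therefore D-good if $l_2\geq4$, and F-good if $l_1\geq l_2+2$.

Fix $\star$. We use auxiliary variables $\pi'\in\fY_0$, $\sigma_1,\sigma_2$ in a block of rank $2$, and $\chi$ in a block of rank $1$. They form a point $\beta$ of a space $\fB$. Put $\Sigma=\sigma_1\boxplus\sigma_2$. For $\Xi=\Pi$ or $\Sigma$, consider the pairs
\[
\begin{array}{c|c|c}
 \star&P(\Xi)&P_0(\Xi)\\ \hline
 \rA&(\pi\boxplus\pi'\boxplus\chi,\ \Xi)&(\Xi,\ \pi'\boxplus\chi)\\
 \rD&(\Xi,\ \pi\boxplus\chi)&(\Xi,\ \pi_0\boxplus\chi)\\
 \rF&(\Xi\boxplus\chi,\ \pi'\boxplus\pi)&(\Xi\boxplus\chi,\ \pi'\boxplus\pi_0)
\end{array}
\]
For $\star=\rA$, the variable $\pi_0$ and all conditions on it are omitted, and every factor involving it is $1$. In each row four families occur. Each occurs once in $P(\Pi),P_0(\Sigma)$ and once in $P(\Sigma),P_0(\Pi)$. The families of ranks $3$ and $5$ have signs $-\epsilon(\chi)$ and $\epsilon(\chi)$. We give those of rank $4$ the sign $-\epsilon(\chi)$. Then Theorem~\ref{thm:pairing} applies to all four pairs.

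Call $\pi,\pi_0$ \emph{linked} if some type of rank $1$ is critical for both. This is automatic in the region (D). A classical triple $(\Pi,\pi,\pi_0)$ is \emph{admissible} if $\pi,\pi_0$ lie in the region $(\star)$ and are linked. A classical $\beta$ is \emph{admissible} for the triple if $\Sigma$ has the type of $\Pi$ and the four pairs interlace. The interlacing means that $\pi'$ (where it occurs) lies in the region (D), and that $\chi$ is critical for $\Pi$ when $\star=\rA,\rD$, or for $\pi$ and $\pi_0$ when $\star=\rF$. These conditions concern only the types and can always be met. So the admissible $\beta$ are dense in $\fB$, for every admissible triple.

\begin{prop}\label{prop:aux}
Let $(\Pi,\pi)$ lie in the region $(\star)$, with $\Pi$ \textup{D}-good. The auxiliary blocks can be chosen so that the following holds for all $S$ and $\varepsilon$. For general $\pi_0$ such that $(\Pi,\pi,\pi_0)$ is admissible and $\Phi(\Pi,\pi_0)\neq0$, there is an admissible $\beta$ for which $D^\varepsilon$ is nonzero on $P(\Sigma)$, $P_0(\Sigma)$ and $P_0(\Pi)$.
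\end{prop}

\begin{proof}
Take the block of $\chi$ from Proposition~\ref{prop:nonvan}(2) for $\Pi$, and the block of $\sigma_1,\sigma_2$ from Proposition~\ref{prop:nonvan}(3) for $\pi$. We choose $\pi_0,\pi',\chi,\sigma_1,\sigma_2$ in this order. By Proposition~\ref{prop:tame}, the nonvanishing of $e^\varepsilon$ between a new variable and the earlier ones excludes only a proper closed subset.

The functions of Theorem~\ref{thm:Hida} are nonzero by (N1). So for general $\pi_0$, we have $D(\pi_0\times\sigma)\neq0$ for general critical $\sigma$. Since $\Pi$ is D-good, we can choose $\pi'$ with this same property, in the region (D), with $D^\varepsilon(\Pi\times\pi')\neq0$. If $\star=\rA,\rD$, choose $\chi$ with $D^\varepsilon(\Pi\times\chi)\neq0$. If $\star=\rF$, use Proposition~\ref{prop:nonvan}(1) to choose $\chi$ with $D^\varepsilon\neq0$ against $\pi$, $\pi_0$ and $\pi'$.

Finally, the pairs of $\sigma_i$ with $\pi,\pi_0,\pi'$ exclude a proper closed subset of its block. So some $\sW^0$-orbit contains infinitely many allowed points of the required type. When $\star=\rA,\rD$, the pair with $\chi$ excludes only finitely many of them, by Proposition~\ref{prop:nonvan}(1). The claim follows from the multiplicativity of $D^\varepsilon$.
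\end{proof}

\subsection{Comparison with sums of two Hida families}

\begin{prop}\label{prop:Q}
There is a nonzero meromorphic function $\cQ$ on $\fX\times\fY\times\fY_0$ with the following properties.
\begin{enumerate}
\item $\cQ(\Pi,\pi,\pi_0)\,\Phi(\Pi,\pi_0)=\Phi(\Pi,\pi)$ at a general admissible triple. This determines $\cQ$.
\item Let $(\Pi,\pi)$ lie in the region $(\star)$, with $\Pi$ \textup{D}-good. For general $\pi_0$ such that the triple is admissible and $\Phi(\Pi,\pi_0)\neq0$, $\cQ$ is regular at the triple and the equality in \textup{(1)} holds.
\item The polar locus of $\cQ$ is the union of the preimages of a finite set $Z_1\subset\sC_1$ and of a divisor $Z_2\subset\fX\times\fY_0$. If $\star=\rA$, then $Z_2$ is the preimage of a divisor of $\sC_2$.
\end{enumerate}
Moreover, a general classical point of $\sC_2$ is \textup{D}-good, and is \textup{F}-good if $l_1>l_2$.
\end{prop}

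\begin{proof}
Fix $(\Pi,\pi)$ as in (2), auxiliary blocks as in Proposition~\ref{prop:aux}, and any $S,\varepsilon$. Let $\cF$ be the field of meromorphic functions on $\fX\times\fY\times\fY_0\times\fB$. Choose one eigenclass over $\cF$ for each of the four families. Write $\cP(\Xi),\cP_0(\Xi)\in\cF$ for their pairings.

Let $\cR(\pi)$ be $e^\varepsilon(\Sigma\times\pi)$ times the functions of Theorem~\ref{thm:Hida} for $(\sigma_1,\pi)$ and $(\sigma_2,\pi)$, with the dominating members dictated by the region. At admissible points $\pi$ dominates exactly $d$ of the $\sigma_i$. So
\[
 \cR(\pi)=\frac{D^\varepsilon(\Sigma\times\pi)}{\Omega(\pi)^d\,\Omega'},\qquad
 \Omega'=1,\quad\Omega(\sigma_1),\quad\Omega(\sigma_1)\Omega(\sigma_2)\qquad\text{for }\star=\rA,\ \rD,\ \rF.
\]
When $\cP(\Sigma)\cP_0(\Pi)\neq0$, put
\begin{equation}\label{eq:Q}
 \cQ'=\frac{\cP(\Pi)\,\cP_0(\Sigma)}{e^\varepsilon(\Pi\times\pi)}\cdot\frac{\cR(\pi)}{\cP(\Sigma)}\cdot\frac{e^\varepsilon(\Pi\times\pi_0)}{\cP_0(\Pi)\,\cR(\pi_0)}.
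\end{equation}
Substitute \eqref{eq:pairing} at an admissible point where the classes specialize and the denominators do not vanish. Each $\wh(c)$ occurs once in the numerator and once in the denominator. The constants $a$ cancel because $\Sigma_\infty\cong\Pi_\infty$. The $L$-values involving $\pi'$ or $\chi$ cancel as well. What remains is
\begin{equation}\label{eq:value}
 \cQ'=\Phi(\Pi,\pi)/\Phi(\Pi,\pi_0).
\end{equation}

Let $y=(\Pi,\pi,\pi_0,\beta)$ be a point given by Proposition~\ref{prop:aux}. Let $O$ be a discrete valuation ring of $\cF$ dominating the local ring at $y$. Choose the four classes over $O$ by Proposition~\ref{prop:DVR}, and then $m$ large enough for all of them. By \eqref{eq:pairing}, the elements $\cP(\Sigma)$ and $\cP_0(\Pi)$ are units of $O$, and so is $\cR(\pi_0)$. In particular, classes with $\cP(\Sigma)\cP_0(\Pi)\neq0$ exist for all $S,\varepsilon$. If $e^\varepsilon(\Pi\times\pi)$ is nonzero at $y$, then $\cQ'\in O$, and its residue is given by \eqref{eq:value}.

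(1) Any eigenclasses over $\cF$ spread out over the complement of a hypersurface. So we can write $\cQ'=f/g$, with $f,g$ regular and $f\,\Phi(\Pi,\pi_0)=g\,\Phi(\Pi,\pi)$ at every admissible point. For a fixed admissible triple, this identity holds on all of $\fB$, by density. Hence the restriction $\cQ$ of $\cQ'$ to any $\beta$ with $g(\cdot,\beta)\neq0$ satisfies (1). The admissible triples at which both values of $\Phi$ are nonzero are dense, by (N1). So $\cQ$ is nonzero and is determined by (1). It follows that $\cQ'=\cQ$ in $\cF$, for every choice of the auxiliary blocks, of $S$ and $\varepsilon$, and of the classes.

(2) By Proposition~\ref{prop:tame}(2), we can choose $S$ and a surjective $\varepsilon$ with $e^\varepsilon(\Pi\times\pi)\neq0$ at the given pair. Then $\cQ$ lies in every $O$ as above, with the residue \eqref{eq:value}. A normal noetherian local domain is the intersection of the discrete valuation rings dominating it. So $\cQ$ is regular at $y$ with the required value.

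(3) Let $Z$ be a polar prime divisor. By Proposition~\ref{prop:tame}(2), we can choose $S,\varepsilon$ so that $e^\varepsilon(\Pi\times\pi)$ does not vanish on $Z$. By flat base change, the eigenclasses of a family over $\cF$ are spanned by those over the ring of that family. So we may choose classes of the latter kind with $\cP(\Sigma)\cP_0(\Pi)\neq0$. The four pairings are then regular functions. Restrict \eqref{eq:Q} to a general $\beta$. The first factor is regular along $Z$, the second depends only on $\pi$, and the third only on $(\Pi,\pi_0)$. Hence $Z$ is the preimage of a divisor of $\fY$ or of $\fX\times\fY_0$.

By (1), $\cQ$ is invariant under $(\Pi,\pi,\pi_0)\mapsto(\kappa\Pi,\kappa^{-1}\pi,\kappa^{-1}\pi_0)$ for classical $\kappa\in\sW^0$. These $\kappa$ are dense. So the polar divisors coming from $\fY$ are stable under $\sW^0$, and come from points of $\sC_1$. For $\star=\rA$ the same argument applies to $\fX$.

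For the last assertion, take $\star=\rD$ or $\rF$ and the nonzero regular function $\cP_0(\Pi)$ just used. A general classical $x_2$ has a classical twist $\Pi$ at which this function is not identically zero on $\fY_0\times\fB$. Fix types making the pair $P_0(\Pi)$ interlace; for $\star=\rF$ this is possible when $l_1>l_2$. For a general $\beta$, and then a general $\pi_0$, of these types, the function is nonzero. By \eqref{eq:pairing}, $D(\Pi\times\pi_0)\neq0$.
\end{proof}

\subsection{The four-variable $p$-adic $L$-functions and their interpolation formulas}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertions on $\sS_\star$ were proved in \S\ref{sec:setup} and Proposition~\ref{prop:Q}. We let $\fY$ run over the finitely many components of $\sC_1\times\sW$, write $\cQ$ for the resulting function on their union, and write $Z_1,Z_2$ for the unions of the polar sets. By normality, a meromorphic function on $\sC_2\times\sC_1\times\sW$ lies in $\cM$ if its poles lie over proper closed subsets of $\sC_1$ and of $\sC_2$. Note also that every component of $\sW$ contains classical points with any given $k$.

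(1) Let $\cL^\rA$ be the restriction of $\cQ$ to $\Pi\in\sC_2\times\{1\}$. It lies in $\cM$ by Proposition~\ref{prop:Q}(3). Let $(\kappa,x)$ be as in the theorem. Proposition~\ref{prop:Q}(2) gives the value at $(\kappa,x)$, and shows that $\cL^\rA$ is regular at a point above $x$ in every component. By the shape of the polar locus, it has no pole along $x$. Uniqueness follows from the density of these points.

(2) By Proposition~\ref{prop:Q}(1) and density, we have
\begin{equation}\label{eq:cocycle}
 \cQ(\Pi,\pi,\pi_1)=\cQ(\Pi,\pi,\pi_0)\,\cQ(\Pi,\pi_0,\pi_1),\qquad \cQ(\Pi,\pi_0,\pi_0)=1
\end{equation}
as meromorphic functions, where $\pi_0,\pi_1\in\fY_0$.

Let $\Pi\in\sS_\star$. Only finitely many types lie in the region. So for one of them, there is a dense set $\cY\subset\fY_0$ of points of that type with $\Phi(\Pi,\cdot)\neq0$. Proposition~\ref{prop:Q}(2), applied on each component to a $\pi$ of the same type, shows that $Z_2$ does not contain $\{\Pi\}\times\fY_0$.

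We may assume that the points of $\cY$ are linked to every $\pi$ in the region. For $\star=\rD$ this is automatic. For $\star=\rF$, the widest type $(-v_3,1-v_2)$ is linked to all types in the region. By \eqref{eq:cocycle}, $\cQ(\Pi,\pi,\cdot)$ is a nonzero meromorphic function for general $\pi\in\fY_0$. Evaluating it at a general point of $\cY$ shows that $\Phi(\Pi,\pi)\neq0$ for general $\pi\in\fY_0$ of the widest type. We replace $\cY$ by the set of these $\pi$. Now Proposition~\ref{prop:Q}(2) applies to every $\pi$ in the region and general $\pi_0\in\cY$. In particular, no such $\pi$ lies over $Z_1$.

Choose $\pi^\circ\in\fY_0$, not over $Z_1$, with $(x_2^\circ,\pi^\circ)\notin Z_2$. Put
\[
 \sU=\{\Pi\in\sC_2:(\Pi,\pi^\circ)\notin Z_2\},\qquad \cL^\star(\Pi,\pi)=\cQ(\Pi,\pi,\pi^\circ).
\]
This function is regular on $\sU\times(\sC_1-Z_1)\times\sW$. So it lies in $\cM$ and has no pole along the points $x$ of the theorem. Let $\Pi\in\sU\cap\sS_\star$. Since $\cL^\star(\Pi,\pi^\circ)=1$, we have $\cL^\star(\Pi,\pi_0)\neq0$ for general $\pi_0\in\cY$. For $\pi$ in the region and general $\pi_0\in\cY$, \eqref{eq:cocycle} gives
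\[
 \cL^\star(\Pi,\pi)=\Phi(\Pi,\pi)\cdot\frac{\cL^\star(\Pi,\pi_0)}{\Phi(\Pi,\pi_0)}.
\]
A single $\pi_0$ serves for any two values of $\pi$, and $\Phi(\Pi,\cdot)$ is not identically zero. So $\cL^\star(\Pi,\cdot)$ is a nonzero constant multiple of $\Phi(\Pi,\cdot)$ on the whole region. We call this constant $\Omega_\star(\Pi)^{-1}$.
\end{proof}

\begin{rmk}\label{rmk:Liu}
In the region (D), the factors \eqref{eq:E} are those of \cite{Liu24}. Comparing the two interpolation formulas shows that the function $\cL^S_{\sC_1,\sC_2,\beta_1,\beta_2}$ of \cite[Theorem~1.0.1]{Liu24} equals $g\cdot\cL^\rD\prod_{\ell\in S-\{p,\infty\}}e_\ell^+$, with $g$ a meromorphic function of $x$ alone. So that function is divisible by its missing Euler factors, up to denominators in $x$. When it is nonzero, this also identifies $(\Omega\,\Omega_\rD)^{-1}$ with its explicit Bessel period factor, up to $g$.
\end{rmk}

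\end{document}
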